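\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\pv}{\mathrm{p.v.}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\energy}{energy}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the oscillatory biest operator with phase $s^b$, $b\neq2$, is bounded on $L^{p_1}\times L^{p_2}\times L^{p_3}$ whenever both $(p_1,p_2)$ and $(p_2,p_3)$ lie in the Lacey--Thiele range, and that for $b=2$ it is bounded for no exponents. The range is larger than the known one even without oscillation. It cannot be enlarged without a new estimate for the bilinear Hilbert transform.
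\end{abstract}

\title[The oscillatory biest beyond the Banach range]{The oscillatory biest operator beyond the Banach range, and its failure for the quadratic phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Benea and Oliveira \cite{BO} introduced the oscillatory biest as part of a program, begun in \cite{BBLV}, on singular integrals that have both a modulation symmetry and an oscillating kernel. They proved that it is bounded in the Banach range for every power of the phase except the square. Here we settle the missing power, and for the other powers we reach every exponent permitted by the present theory of the bilinear Hilbert transform.

\subsection{Modulation invariance}
Write $e(u)=e^{2\pi iu}$ and $M_\tau f(x)=e(\tau x)f(x)$. For $\beta\neq0,-1$ let
\[
H_\beta(f,g)(x)=\pv\int_\R f(x-t)g(x+\beta t)\frac{\mathrm{d}t}{t}.
\]
The following theorem is due to Lacey and Thiele \cite{LT1,LT2}.

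\begin{thmx}\label{thm:LT}
$H_\beta$ maps $L^{q_1}\times L^{q_2}$ into $L^q$ if $1<q_1,q_2\le\infty$ and $0<\frac1q=\frac1{q_1}+\frac1{q_2}<\frac32$.
\end{thmx}

For trilinear operators we always take $1<p_j\le\infty$, and we put $\alpha_j=1/p_j$ and $1/p=\alpha_1+\alpha_2+\alpha_3$. We denote by $\|U\|_\alpha$ the best constant in $\|U(f_1,f_2,f_3)\|_p\le C\prod_j\|f_j\|_{p_j}$ for Schwartz functions. Theorem \ref{thm:LT} applies to both $(p_1,p_2)$ and $(p_2,p_3)$ exactly when $\alpha$ belongs to
\[
\cR=\big\{\alpha\in[0,1)^3:\ 0<\alpha_1+\alpha_2<\tfrac32,\quad 0<\alpha_2+\alpha_3<\tfrac32\big\}.
\]
The \emph{biest} is the operator
\[
T(f_1,f_2,f_3)(x)=\int_{\xi_1<\xi_2<\xi_3}\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)\,e(x(\xi_1+\xi_2+\xi_3))\dd\xi .
\]
Muscalu, Tao and Thiele bounded it on a proper subset of $\cR$.\footnote{The range in \cite[Theorem 1.2]{MTT3} is $\mathbf D'\cap\mathbf D''$, where $\mathbf D'$ is given by twelve vertices and $\mathbf D''$ is its image under $1\leftrightarrow3$. With $\alpha_4=1-1/p$, the twelve facets of $\mathbf D'$ correspond to the inequalities $\alpha_1,\dots,\alpha_4<1$, $\alpha_1,\alpha_2>-\frac12$, $0<\alpha_1+\alpha_2<\frac32$, and $2\alpha_i-\alpha_{i'}+2\alpha_j<\frac72$ for $\{i,i'\}=\{1,2\}$, $j\in\{3,4\}$. For $\alpha_1,\alpha_2,\alpha_3\ge0$ the intersection is the range in Theorem \ref{thm:MTT}.}

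\begin{thmx}[\cite{MTT3}]\label{thm:MTT}
$\|T\|_\alpha<\infty$ if $\alpha\in\cR$ and $2\alpha_1-\alpha_2+2\alpha_3<\frac72$.
\end{thmx}

Jung \cite{J} obtained the same range for more general product symbols.

\subsection{Oscillating kernels}
For a real phase $\phi$, the \emph{oscillatory biest} is
\[
B^\phi(f_1,f_2,f_3)(x)=\pv\iint_{\R^2}f_1(x-t)f_2(x+t+s)f_3(x-s)\,e(\phi(s))\,\frac{\mathrm{d}t}{t}\frac{\mathrm{d}s}{s}.
\]
As in \cite{BO}, $s^b$ means $\sgn(s)|s|^b$ when $b$ is not an integer.

\begin{thmx}[\cite{BO}]\label{thm:BO}
If $\phi(s)=s^b$ with $b\in(0,\infty)\setminus\{2\}$, then $\|B^\phi\|_\alpha<\infty$ for $1<p_1,p_2,p_3<\infty$ and $p\ge1$.
\end{thmx}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $b>0$ and $\phi(s)=s^b$.
\begin{enumerate}
\item[(i)] If $b\ne2$, then $\|B^\phi\|_\alpha<\infty$ for every $\alpha\in\cR$.
\item[(ii)] If $b=2$, there are no exponents for which $B^\phi$ maps $L^{p_1}\times L^{p_2}\times L^{p_3}$ into $L^p$, or even into $L^{p,\infty}$.
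\item[(iii)] If $\|B^\phi\|_\alpha<\infty$, then $H_1$ satisfies the strong H\"older-type estimate on both $L^{p_1}\times L^{p_2}$ and $L^{p_2}\times L^{p_3}$.
\end{enumerate}
\end{theorem}

Part (i) includes $L^2\times L^2\times L^2\to L^{2/3}$ and allows $p$ arbitrarily close to $\frac25$. Its proof also removes the last condition from Theorem \ref{thm:MTT}. For example, the bound for $T$ on $L^r\times L^\infty\times L^r$ with $1<r\le\frac87$ appears to be new.

We do not decide the exponents with $\alpha_1+\alpha_2\ge\frac32$ or $\alpha_2+\alpha_3\ge\frac32$. By (iii), any bound there would give a strong estimate for the bilinear Hilbert transform into some $L^q$ with $q\le\frac23$. To our knowledge this is open; see \cite{AG,Hu} for recent endpoint results.

The failure at $b=2$ can be measured. For a real polynomial $\phi(s)=\sum_{j=0}^dc_js^j$ of degree $d\ge3$, put
\[
\kappa(\phi)=\frac{|c_2|}{\max_{j\ge3}|c_j|^{2/j}},\qquad L(\phi)=\log(3+\kappa(\phi)).
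\]

\begin{theorem}\label{thm:poly}
Let $\phi$ be a real polynomial of degree $d$ and let $\alpha\in\cR$. Then $\|B^\phi\|_\alpha<\infty$ if and only if $d\ne2$. For $d\ge3$, with constants depending only on $d$ and $\alpha$,
\[
\|B^\phi\|_\alpha\sim L(\phi)\quad\text{if }p\ge1,\qquad L(\phi)\lesssim\|B^\phi\|_\alpha\lesssim L(\phi)^6\quad\text{if }p<1.
\]
\end{theorem}

This contrasts with the bilinear theorem of Christ, Li, Tao and Thiele \cite{CLTT}, whose bounds do not depend on the coefficients of the phase. Corollary \ref{cor:two} below allows oscillation in both $t$ and $s$. A related hybrid operator, in which the curvature sits in the arguments of the functions, is studied in \cite{BBL}.

Several ingredients come from earlier work. From \cite{BO} we take the dyadic decomposition in $s$ and the splitting of each piece into three ranges of $t$, two of which are compositions of bilinear operators; we carry this out in physical space. The decay comes from a Cauchy--Schwarz argument of the kind used in \cite{CLTT}. The obstacle to $p<1$ in \cite{BO} is the use of Minkowski's inequality, which we replace by a consequence of the Nikishin--Maurey factorization theory \cite{Ma}. The extension of Theorem \ref{thm:MTT} combines the tile estimates of \cite{MTT3} with one more localization, in the spirit of \cite{BM}. Finally, the counterexample uses chirps, as in \cite{MTT4}, to expose the logarithmic divergence of the kernel $e(ts)/(ts)$ that underlies Fefferman's example \cite{F}.

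We write $A\lesssim B$ for $A\le CB$, where $C$ may depend on the exponents and on $b$ or $d$, and $A\sim B$ for $A\lesssim B\lesssim A$.

\subsection{Organization}
Section \ref{sec:red} decomposes the operator and collects some tools. Section \ref{sec:nonosc} treats the non-oscillatory part. Sections \ref{sec:nodecay} and \ref{sec:decay} estimate a single scale, first without decay and then with it. The upper bounds are assembled in Section \ref{sec:final}, and the negative results are proved in Section \ref{sec:lower}.

\section{Initial reductions}\label{sec:red}

\subsection{Space localization}
Three operations leave $\|B^\phi\|_\alpha$ unchanged: adding an affine function to $\phi$ (modulate $f_3$), dilating the argument of $\phi$, and replacing $\phi$ by $-\phi$ (conjugate). In particular we may assume $\phi(0)=0$.

Fix an even smooth function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\rho(s)=(\chi(s)-\chi(2s))/s$, which is supported where $\frac14\le|s|\le1$. For $k_0\in\Z$ and $s\neq0$,
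\begin{equation}\label{eq:kernel}
\frac{e(\phi(s))}{s}=\frac{\chi(2^{-k_0}s)}{s}+\sum_{k\in\Z}2^{-k}a_k(2^{-k}s),\qquad a_k(s)=\rho(s)\big(e(\phi(2^ks))-\one_{k\le k_0}\big).
\end{equation}
Accordingly $B^\phi=B^{\mathrm{low}}+\sum_kB_k$, with pointwise convergence for Schwartz inputs. By dilation, $\|B_k\|_\alpha=\|S_{a_k}\|_\alpha$, where
\[
S_a(f_1,f_2,f_3)(x)=\int_\R a(s)\,f_3(x-s)\,H_1\big(f_1,f_2(\cdot+s)\big)(x)\dd s .
\]
We measure the oscillation of an amplitude $a$ by
\[
\gamma(a)=\int_\R\|\widehat{\Delta_ha}\|_\infty\dd h,\qquad \Delta_ha(s)=a(s+h)\overline{a(s)}.
\]
The upper bounds rest on the next two theorems. Here $B^0$ is the operator with zero phase.

\begin{theorem}\label{thm:low}
For every $\alpha\in\cR$, the norms $\|T\|_\alpha$, $\|B^0\|_\alpha$ and $\|B^{\mathrm{low}}\|_\alpha$ are finite, the last one uniformly in $k_0$.
\end{theorem}

\begin{theorem}\label{thm:single}
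Let $\alpha\in\cR$. There is $\delta=\delta(\alpha)>0$ such that, if $a$ is smooth and supported in $[-1,1]$, with $|a|\le1$ and $|a'|\le\lambda$ for some $\lambda\ge3$, then
\[
\|S_a\|_\alpha\lesssim(\log\lambda)^3\,\big(\gamma(a)+\lambda^{-1}\big)^\delta .
\]
If $p\ge1$, then also $\|S_a\|_\alpha\lesssim1$.
\end{theorem}

\subsection{A substitute for Minkowski's inequality}

\begin{lemma}\label{lem:mink}
Let $1<r\le\infty$ and $0<q<\infty$. Let $U$ be linear, with $\|Ug\|_q\le A\|g\|_r$ for Schwartz $g$. Let $(g_\tau)_{\tau\in\R}$ be Schwartz functions such that $\|g_\tau\|_r\le1$ and $Ug_\tau(x)$ is continuous in $(\tau,x)$. Then, for $0\le w\in L^1(\R)$,
\[
\Big\|\int|Ug_\tau|\,w(\tau)\dd\tau\Big\|_q\lesssim_{q,r}A\|w\|_1 .
\]
\end{lemma}

\begin{proof}
For $q\ge1$ this is Minkowski's inequality, so let $q<1$. By Riemann sums and Fatou's lemma, it suffices to bound a finite convex combination $\sum_jw_j|Ug_j|$.

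If $r<\infty$, we follow \cite{Ma}. Fix $1<\sigma<\min(r,2)$ and independent standard symmetric $\sigma$-stable random variables $X_j$. We have $\mathbb E|\sum X_jz_j|^q\sim(\sum|z_j|^\sigma)^{q/\sigma}$ for scalars $z_j$. Also $L^r$ has stable type $\sigma$, that is, $\mathbb E\|\sum X_jh_j\|_r^q\lesssim(\sum\|h_j\|_r^\sigma)^{q/\sigma}$. Hence
\[
\Big\|\sum_jw_j|Ug_j|\Big\|_q^q\le\Big\|\Big(\sum_jw_j|Ug_j|^\sigma\Big)^{1/\sigma}\Big\|_q^q\sim\mathbb E\Big\|U\Big(\sum_jX_jw_j^{1/\sigma}g_j\Big)\Big\|_q^q\lesssim A^q .
\]
If $r=\infty$, we use Kalton's extension of Krivine's theorem \cite[Theorem 3.3]{K}. For a bounded operator $U:C_0(\R)\to L^q$ of norm at most $A$, it gives
\[
\Big\|\Big(\sum|Uh_j|^2\Big)^{1/2}\Big\|_q\lesssim A\Big\|\Big(\sum|h_j|^2\Big)^{1/2}\Big\|_\infty .
\]
Take $h_j=w_j^{1/2}g_j$ and apply Cauchy--Schwarz.
\end{proof}

Let $H_\beta^{<R}$ be $H_\beta$ with kernel $\chi(t/R)/t$, and let $H_\beta^{>R}=H_\beta-H_\beta^{<R}$. Since $\chi(t/R)=\int\hat\chi(\tau)e(\tau t/R)\dd\tau$,
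\begin{equation}\label{eq:trunc}
|H_\beta^{<R}(f,g)|\le\int|\hat\chi(\tau)|\,|H_\beta(M_{-\tau/R}f,g)|\dd\tau .
\end{equation}
By Lemma \ref{lem:mink}, Theorem \ref{thm:LT} therefore holds for $H_\beta^{<R}$ and $H_\beta^{>R}$, uniformly in $R$.

\subsection{Local averages}
Put $\av{G}_{r,u}(x)=\big(\frac1{2u}\int_{x-u}^{x+u}|G|^r\big)^{1/r}$, with the usual meaning for $r=\infty$. By Jensen's inequality and Fubini's theorem,
\begin{equation}\label{eq:jensen}
\|G\|_q\le\|\av G_{r,u}\|_q\quad\text{if }q\le r,\qquad\|\av G_{r,u}\|_q\le\|G\|_q\quad\text{if }q\ge r .
\end{equation}
From now on $\beta\in\{\frac12,1\}$. Consider the positive operators
\begin{align*}
\Gamma_u(f,g)(x)&=\frac1u\int_{|t|\le u}|f(x-t)g(x+\beta t)|\dd t,\\
\Pi_{u,v}(f_1,f_2,f_3)(x)&=\frac1{uv}\int_{|t|\le u}\int_{|s|\le v}|f_1(x-t)f_2(x+t+s)f_3(x-s)|\dd s\dd t .
\end{align*}
Up to dilations, $\Gamma_u$ is locally dominated by a convolution of $|f|$ and $|g|$. So Young's inequality gives, for $1\le r,q_1,q_2\le\infty$,
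\begin{equation}\label{eq:young}
\av{\Gamma_u(f,g)}_{r,u}\lesssim\av f_{q_1,2u}\,\av g_{q_2,2u}\qquad\text{if }\ \tfrac1r\ge\tfrac1{q_1}+\tfrac1{q_2}-1 .
\end{equation}

\begin{lemma}\label{lem:pos}
\textup{(a)} If $q_1,q_2\ge1$, $\frac1q=\frac1{q_1}+\frac1{q_2}$ and $0<w\le u$, then $G=\Gamma_u(f,g)$ satisfies
\[
\|G\|_q+\|\av G_{1,w}\|_q\lesssim\|f\|_{q_1}\|g\|_{q_2}.
\]
\textup{(b)} $\|\Pi_{u,v}\|_\alpha\lesssim1$ for all $\alpha\in[0,1)^3$, uniformly in $u,v>0$.
\end{lemma}

\begin{proof}
When the target exponent is at least $1$, both parts follow from the inequalities of Minkowski and H\"older. So assume that it is less than $1$.

(a) If $F$ is $G$ or $\av G_{1,w}$, then $\av F_{1,u}\lesssim\av G_{1,2u}\lesssim\av f_{1,4u}\av g_{1,4u}$ by \eqref{eq:young}. Now use \eqref{eq:jensen} and H\"older's inequality.

(b) By symmetry assume $u\le v$. Let $G=\Gamma_{2v}(f_3,f_2)$ with $\beta=1$. The substitution $\sigma=s+t/2$ gives $\Pi_{u,v}\lesssim\Gamma_u(f_1,G)$ with $\beta=\frac12$. By \eqref{eq:jensen} and \eqref{eq:young},
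\[
\|\Pi_{u,v}(f_1,f_2,f_3)\|_p\lesssim\|\av{f_1}_{1,2u}\av G_{1,2u}\|_p ,
\]
and we conclude with H\"older's inequality and (a).
\end{proof}

\subsection{Further decomposition of $S_a$}
Let $a$ and $\lambda$ be as in Theorem \ref{thm:single}. Write $1/t=K_1+K_2+K_3$, where
\[
K_1(t)=\frac{\chi(\lambda^2t)}{t},\qquad K_3(t)=\frac{1-\chi(t/\lambda)}{t},
\]
and split $S_a=S^{(1)}+S^{(2)}+S^{(3)}$ accordingly. Then $|K_2(t)|\le1/|t|$, and $K_2$ is supported where $\frac12\lambda^{-2}\le|t|\le\lambda$. Define
\[
A_\beta(f,g)(x)=\int_\R f(x-s)g(x+\beta s)a(s)\dd s .
\]

In $S^{(1)}$ we replace $a(s)$ by $a(s+t/2)$. The difference is at most $\lambda|t|\one_{|s|\le2}$, so the error is $O(\lambda^{-1}\Pi_{\lambda^{-2},2})$. After the substitution $\sigma=s+t/2$, the main term is
\[
\mathfrak M^{(1)}=H_{1/2}^{<\lambda^{-2}}\big(f_1,A_1(f_3,f_2)\big).
\]
In $S^{(3)}$ we replace $K_3(t)$ by $K_3(t+s/2)$. We have
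\begin{equation}\label{eq:K3}
|K_3(t+h)-K_3(t)|\lesssim(\lambda+|t|)^{-2}\qquad\text{for }|h|\le2,
\end{equation}
so the error is $O(\lambda^{-1}\sum_{j\ge0}2^{-j}\Pi_{2^j\lambda,1})$. After the substitution $t'=t+s/2$, the main term is
\[
\mathfrak M^{(3)}=A_{1/2}\big(f_3,H_1^{>\lambda}(f_1,f_2)\big).
\]
Since $\|\cdot\|_p^{\min(p,1)}$ is subadditive, Lemma \ref{lem:pos}(b) yields, for every $\alpha$,
\begin{equation}\label{eq:split}
S_a=\mathfrak M^{(1)}+S^{(2)}+\mathfrak M^{(3)}+\mathfrak R,\qquad\|\mathfrak R\|_\alpha\lesssim\lambda^{-1}.
\end{equation}

\section{The non-oscillatory part}\label{sec:nonosc}

This section proves Theorem \ref{thm:low}. The point is the following estimate.

\begin{proposition}\label{prop:corner}
If $1<p_1,p_3<2$ and $\frac1p=\frac1{p_1}+\frac1{p_3}$, then
\[
\|T(f_1,f_2,f_3)\|_p\lesssim\|f_1\|_{p_1}\|f_2\|_\infty\|f_3\|_{p_3}\qquad\text{for all }f_2\in L^2\cap L^\infty .
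\]
\end{proposition}

\subsection{The model and the known tile estimates}
We use the terminology of \cite[Sections 4--6]{MTT3}; ``energy'' stands for the modified energy defined there. By \cite[Sections 1 and 4]{MTT3}, $T$ is a sum of three operators.

One of them has a symbol with $|\partial^\nu m(\xi)|\lesssim\dist(\xi,\R(1,1,1))^{-|\nu|}$. By \cite[Theorem 1.1]{MTT1} with $n=4$ and $k=1$, such an operator is bounded for all $\alpha\in[0,1)^3$ with $0<\alpha_1+\alpha_2+\alpha_3<\frac52$. This covers the exponents of Proposition \ref{prop:corner}.

The other two, paired with a function $f_4$, are superpositions with integrable weights of limits of the following model forms and of their images under $f_1\leftrightarrow f_3$:
\begin{align*}
\Lambda_{\mathbf P,\mathbf Q}&=\sum_{Q\in\mathbf Q}|I_Q|^{-1/2}\langle f_1,\Phi_{Q_1}\rangle\langle f_2,\Phi_{Q_2}\rangle\,c_Q,\\
c_Q&=\sum_{P\in\mathbf P:\ \omega_{Q_3}\subseteq\omega_{P_1}}|I_P|^{-1/2}\langle f_3,\tilde\Phi_{P_2}\rangle\langle f_4,\tilde\Phi_{P_3}\rangle\langle\Phi_{Q_3},\tilde\Phi_{P_1}\rangle .
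\end{align*}
Here $\mathbf P$ and $\mathbf Q$ are finite sparse collections of tri-tiles of rank one, and $\Phi,\tilde\Phi$ are $L^2$-normalized wave packets.

Fix a large $N$. For a tri-tile $Q$ and a set $E$, put
\[
\mu_Q(E)=\frac1{|I_Q|}\int_E\Big(1+\frac{\dist(x,I_Q)}{|I_Q|}\Big)^{-N-1}\dd x .
\]
We quote three facts from \cite{MTT3}. They hold for arbitrary such collections, for every $N\geq1$, and for $|f_j|\le\one_{E_j}$.
\begin{enumerate}
\item[(F1)] If $\theta_1,\theta_2,\theta_3\in[0,1)$ have sum $1$, then any three sequences on $\mathbf Q$ satisfy
\[
\Big|\sum_Q|I_Q|^{-1/2}z^{(1)}_Qz^{(2)}_Qz^{(3)}_Q\Big|\lesssim\prod_{j=1}^3\size_j(z^{(j)})^{\theta_j}\energy_j(z^{(j)})^{1-\theta_j}.
\]
\item[(F2)] For $j=1,2$, the sequence $\langle f_j,\Phi_{Q_j}\rangle$ has $\size_j\lesssim\sup_{Q\in\mathbf Q}\mu_Q(E_j)$ and $\energy_j\lesssim|E_j|^{1/2}$.
\item[(F3)] For $0<\theta<1$,
\begin{align*}
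\size_3(c)&\lesssim\sup_{Q\in\mathbf Q}\mu_Q(E_3)^{1-\theta}\mu_Q(E_4)^\theta,\\
\energy_3(c)&\lesssim\Big(|E_4|^{1/2}\sup_{P\in\mathbf P}\mu_P(E_3)\Big)^{1-\theta}\Big(|E_3|^{1/2}\sup_{P\in\mathbf P}\mu_P(E_4)\Big)^{\theta}.
\end{align*}
\end{enumerate}
Facts (F1) and (F2) are in Section 6 of \cite{MTT3}. The bounds (F3) are the size and energy estimates proved in its later sections for the sequence called $a^{(3)}_{Q_3}$ there; their Walsh counterparts are \cite[Lemmas 6.3 and 6.4]{MTT2}.

\subsection{Proof of Proposition \ref{prop:corner}}
Let $|f_2|\le1$, and let $E_1,E_3,E_4$ have finite positive measure. We shall find $E_4'\subset E_4$ with $|E_4'|\ge\frac12|E_4|$, independent of the model form, such that
\begin{equation}\label{eq:rwt}
|\Lambda_{\mathbf P,\mathbf Q}|\lesssim|E_1|^{\alpha_1}|E_3|^{\alpha_3}|E_4|^{1-\alpha_1-\alpha_3}
\end{equation}
whenever $|f_1|\le\one_{E_1}$, $|f_3|\le\one_{E_3}$, $|f_4|\le\one_{E_4'}$ and $\frac12<\alpha_1,\alpha_3<1$. This set of exponents is open and invariant under $1\leftrightarrow3$. The proposition therefore follows from \eqref{eq:rwt} by the restricted-type interpolation of \cite[Lemma 3.11]{MTT1}, with $f_2$ frozen.

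After a dilation by a power of $4$, we may assume $1\le|E_4|<4$. Let $\mathcal M$ be the Hardy--Littlewood maximal operator, and set
\[
\Omega=\{\mathcal M\one_{E_1}>C|E_1|\}\cup\{\mathcal M\one_{E_3}>C|E_3|\},\qquad E_4'=E_4\setminus\Omega,
\]
with $C$ so large that $|\Omega|\le\frac12$. The \emph{depth} of a tri-tile $Q$ is the least $n\ge0$ such that $2^nI_Q\not\subset\Omega$. A tri-tile of depth $n$ satisfies
\begin{equation}\label{eq:depth}
\mu_Q(E_1)\lesssim2^n|E_1|,\qquad\mu_Q(E_3)\lesssim\min(1,2^n|E_3|),\qquad\mu_Q(E_4')\lesssim2^{-Nn}.
\end{equation}
Let $\mathbf P_{n'}$ consist of the $P\in\mathbf P$ of depth $n'$. Let $\mathbf Q_{n,m}$ consist of the $Q\in\mathbf Q$ of depth $n$ with $2^{-m}\le\mu_Q(E_1)<2^{1-m}$. This collection is empty unless $2^{-m}\lesssim2^n|E_1|$.

The parameter $m$ localizes $f_2$. Suppose that $\mathbf Q_{n,m}$ is nonempty, and let
\[
V_l=\bigcup_{Q\in\mathbf Q_{n,m}}2^lI_Q\quad(l\ge0),\qquad V_{-1}=\emptyset .
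\]
On $V_l$ we have $\mathcal M\one_{E_1}\gtrsim2^{-l-m}$, so $|V_l|\lesssim2^{l+m}|E_1|$. Moreover $\mu_Q(V_l\setminus V_{l-1})\lesssim2^{-Nl}$ for $Q\in\mathbf Q_{n,m}$.

Consider the form with collections $\mathbf P_{n'}$, $\mathbf Q_{n,m}$ and with $f_2\one_{V_l\setminus V_{l-1}}$ in place of $f_2$. By (F2), (F3) and \eqref{eq:depth}, its three sequences obey the following bounds, up to constants.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|c|c|}
\hline
 & size & energy\\ \hline
first sequence & $2^{-m}$ & $|E_1|^{1/2}$\\ \hline
second sequence & $2^{-Nl}$ & $(2^{l+m}|E_1|)^{1/2}$\\ \hline
$c_Q$ & $2^{-Nn/2}$ & $2^{-(N\theta-1)n'}|E_3|^{1-\theta/2}$\\ \hline
\end{tabular}
\end{center}
Take $\theta_1=2\alpha_1-1$. Choose $0<\theta_3<\min(\theta_1,1-\theta_1,1-\alpha_3)$, and put $\theta_2=1-\theta_1-\theta_3>0$. Since $\frac12<\alpha_3/(1-\theta_3)<1$, there is $\theta\in(0,1)$ with $(1-\theta/2)(1-\theta_3)=\alpha_3$. For $N$ large enough, (F1) bounds the form by a constant times
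\[
2^{-l-2n-n'}\;2^{-m(\theta_1-\theta_3)/2}\;|E_1|^{(1+\theta_3)/2}\;|E_3|^{\alpha_3}.
\]
We sum first in $l$, and then over the $m$ with $2^{-m}\lesssim2^n|E_1|$. The result is at most a constant times
\[
2^{-n-n'}|E_1|^{(1+\theta_1)/2}|E_3|^{\alpha_3}=2^{-n-n'}|E_1|^{\alpha_1}|E_3|^{\alpha_3}.
\]
Summing in $n$ and $n'$ proves \eqref{eq:rwt}. \qed

\subsection{Proof of Theorem \ref{thm:low}}
Suppose that $\alpha\in\cR$ is not covered by Theorem \ref{thm:MTT}. Then $\alpha_1,\alpha_3>\frac34$ and $\alpha_2<\frac12$. The operator $T$ is bounded at $(\alpha_1,\frac12,\alpha_3)$ by Theorem \ref{thm:MTT}, and at $(\alpha_1,0,\alpha_3)$ by Proposition \ref{prop:corner}. We interpolate in $f_2$. Here and below we use the linear or multilinear Riesz--Thorin theorem, which remains valid for target exponents less than $1$ \cite[Section 7.2]{G}. Thus $T$ is bounded throughout $\cR$.

The symbol of $\pi^{-2}B^0$ is
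\[
\sgn(\xi_2-\xi_1)\sgn(\xi_3-\xi_2)=4\cdot\one_{\xi_1<\xi_2<\xi_3}-\sgn(\xi_2-\xi_1)-\sgn(\xi_3-\xi_2)-1 .
\]
So $B^0$ is a linear combination of $T$, $H_1(f_1,f_2)f_3$, $f_1H_1(f_2,f_3)$ and $f_1f_2f_3$, all of which are bounded in $\cR$. Finally, as in \eqref{eq:trunc},
\[
|B^{\mathrm{low}}(f_1,f_2,f_3)|\le\int|\hat\chi(\tau)|\,|B^0(f_1,f_2,M_{-2^{-k_0}\tau}f_3)|\dd\tau ,
\]
and Lemma \ref{lem:mink} applies. \qed

\section{Boundedness of $S_a$ without decay}\label{sec:nodecay}

If $\alpha\in\cR$ and $p\ge1$, then Minkowski's inequality and Theorem \ref{thm:LT} give $\|S_a\|_\alpha\lesssim1$, as observed in \cite{BO}. We now show that
\begin{equation}\label{eq:nodecay}
\|S_a\|_\alpha\lesssim(\log\lambda)^3\qquad\text{for all }\alpha\in\cR .
\end{equation}
Assume $p<1$ and use \eqref{eq:split}. The term $S^{(2)}$ is dominated by a sum of $O(\log\lambda)$ operators $\Pi_{2^j,1}$. Hence $\|S^{(2)}\|_\alpha\lesssim(\log\lambda)^{1/p}\le(\log\lambda)^3$. The two main terms will be bounded uniformly.

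\subsection{The operator $\mathfrak M^{(1)}$}
Let $G=A_1(f_3,f_2)$, and define $r$ and $q$ by
\[
\tfrac1r=\min(\alpha_2+\alpha_3,\tfrac12),\qquad\tfrac1q=\alpha_1+\tfrac1r .
\]
Then $q\ge p$, and $(p_1,r)$ lies in the range of Theorem \ref{thm:LT}. The kernel $K_1$ is supported in $[-1,1]$. Applying the truncated form of Theorem \ref{thm:LT} to smooth cutoffs of $f_1$ and $G$, we get
\[
\av{\mathfrak M^{(1)}}_{q,1}\lesssim\av{f_1}_{p_1,3}\,\av G_{r,3}.
\]
Since $\alpha_2+\alpha_3<\frac32$, we have $\frac1r\ge\alpha_2+\alpha_3-1$. So \eqref{eq:young} gives $\av G_{r,3}\lesssim\av{f_2}_{p_2,6}\av{f_3}_{p_3,6}$. Now \eqref{eq:jensen} and H\"older's inequality yield $\|\mathfrak M^{(1)}\|_\alpha\lesssim1$.

\subsection{The operator $\mathfrak M^{(3)}$}
Let $F=H_1^{>\lambda}(f_1,f_2)$ and $\frac1q=\alpha_1+\alpha_2$. By \eqref{eq:jensen}, \eqref{eq:young} and H\"older's inequality,
\[
\|\mathfrak M^{(3)}\|_p\le\|\av{\mathfrak M^{(3)}}_{1,1}\|_p\lesssim\|\av F_{1,2}\|_q\,\|f_3\|_{p_3}.
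\]
It remains to prove that
\begin{equation}\label{eq:amalgam}
\|\av F_{1,2}\|_q\lesssim\|f_1\|_{p_1}\|f_2\|_{p_2}.
\end{equation}
For $q<1$ this is stronger than the bound for $\|F\|_q$. The idea is that a short translation of $F$ can be transferred to $f_2$ alone. Indeed,
\[
F(x+h)=\int f_1(x-t)f_2(x+2h+t)K_3(t+h)\dd t ,
\]
and so \eqref{eq:K3} gives
\[
\av F_{1,2}\lesssim\int_{-2}^2\big|H_1^{>\lambda}\big(f_1,f_2(\cdot+2h)\big)\big|\dd h+\sum_{j\ge0}2^{-j}\,\Gamma_{2^j}\big(f_1,\av{f_2}_{1,4}\big),
\]
where $\Gamma$ is taken with $\beta=1$. The integral is controlled by Lemma \ref{lem:mink} with $U=H_1^{>\lambda}(f_1,\cdot)$. The series is controlled by Lemma \ref{lem:pos}(a). This proves \eqref{eq:amalgam}, and with it \eqref{eq:nodecay}.

\section{Boundedness of $S_a$ with decay}\label{sec:decay}

\begin{lemma}\label{lem:decay}
Let $|a|\le1$, with support in $[-1,1]$. If $4\le q_1,q_2\le\infty$ and $\frac1q=\frac1{q_1}+\frac1{q_2}>0$, then
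\[
\|A_\beta(f,g)\|_q\lesssim\gamma(a)^{1/q}\|f\|_{q_1}\|g\|_{q_2}.
\]
\end{lemma}

\begin{proof}
Expanding the square and applying Plancherel's theorem, we obtain
\[
\|A_\beta(f,g)\|_2^2=\iint\widehat{\Delta_{-h}f}(\xi)\,\widehat{\Delta_{\beta h}g}(-\xi)\,\widehat{\Delta_ha}((1+\beta)\xi)\dd\xi\dd h\le\gamma(a)\|f\|_4^2\|g\|_4^2 .
\]
Because $a$ is supported in $[-1,1]$, this localizes to $\av{A_\beta(f,g)}_{2,1}\lesssim\gamma(a)^{1/2}\av f_{4,2}\av g_{4,2}$. By H\"older's inequality we also have $\av{A_\beta(f,g)}_{\infty,1}\lesssim\av f_{4,2}\av g_{4,2}$. Since $q\ge2$, it follows that
\[
\av{A_\beta(f,g)}_{q,1}\lesssim\gamma(a)^{1/q}\av f_{4,2}\av g_{4,2}.
\]
Take $L^q$ norms and use \eqref{eq:jensen}.
\end{proof}

Now let $\alpha\in\cR$ with $p\ge4$. Lemma \ref{lem:decay} and the truncated form of Theorem \ref{thm:LT} give
\[
\|\mathfrak M^{(1)}\|_\alpha\lesssim\gamma(a)^{\alpha_2+\alpha_3},\qquad\|\mathfrak M^{(3)}\|_\alpha\lesssim\gamma(a)^{1/p}.
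\]
For the middle term we write
\begin{equation}\label{eq:middle}
S^{(2)}(f_1,f_2,f_3)(x)=\int K_2(t)\,f_1(x-t)\,A_1\big(f_3,f_2(\cdot+t)\big)(x)\dd t .
\end{equation}
Since $\|K_2\|_1\lesssim\log\lambda$, Minkowski's inequality gives $\|S^{(2)}\|_\alpha\lesssim\gamma(a)^{\alpha_2+\alpha_3}\log\lambda$. As $\gamma(a)\le8$, we deduce from \eqref{eq:split} that
\begin{equation}\label{eq:decay}
\|S_a\|_\alpha\lesssim(\log\lambda)\big(\gamma(a)+\lambda^{-1}\big)^{\alpha_2+\alpha_3}\qquad\text{for }\alpha\in\cR,\ p\ge4 .
\end{equation}

\section{Final interpolation}\label{sec:final}

\subsection{Proof of Theorem \ref{thm:single}}
Let $\alpha\in\cR$. For small $\varepsilon>0$, the point $\alpha'=(1+\varepsilon)\alpha$ lies in $\cR$, so \eqref{eq:nodecay} holds there. The point $\alpha''=\alpha/12$ satisfies the hypotheses of \eqref{eq:decay}. Since $\alpha$ lies strictly between $\alpha'$ and $\alpha''$, the theorem follows by interpolation. If $\alpha_j=0$, then $\alpha_j'=\alpha_j''=0$, and we keep $f_j$ frozen. \qed

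\subsection{Proof of Theorem \ref{thm:main}(i)}
If $b=1$, the phase is affine and Theorem \ref{thm:low} applies. Otherwise use \eqref{eq:kernel} with $k_0=0$.

For $k\le0$ we have $\|a_k\|_{C^1}\lesssim2^{kb}$. Theorem \ref{thm:single} with $\lambda=3$, applied to $a_k/\|a_k\|_{C^1}$, gives $\|B_k\|_\alpha\lesssim2^{kb}$.

For $k>0$, split $a_k=a_k^++a_k^-$ according to the sign of $s$. These amplitudes are $O(1)$, and their derivatives are $O(2^{kb})$. Since $b\ne1,2$, the third derivative of $2^{kb}s^b$ has constant sign and size $\sim2^{kb}$ on each of the intervals $\pm[\frac14,1]$. Hence the phase of the integral defining $\widehat{\Delta_ha_k^\pm}(\xi)$ has second derivative of size $\gtrsim2^{kb}|h|$. By van der Corput's lemma,
\[
\gamma(a_k^\pm)\lesssim\int_{-2}^2(2^{kb}|h|)^{-1/2}\dd h\lesssim2^{-kb/2}.
\]
Theorem \ref{thm:single} with $\lambda\sim2^{kb}$ now gives $\|B_k\|_\alpha\lesssim k^32^{-\delta kb/2}$.

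Thus $\sum_k\|B_k\|_\alpha^{\min(p,1)}<\infty$, and Theorem \ref{thm:low} completes the proof. \qed

\subsection{The upper bounds in Theorem \ref{thm:poly}}
The case $d\le1$ is Theorem \ref{thm:low}. Let $d\ge3$, and normalize so that $c_0=c_1=0$ and $\max_{j\ge3}|c_j|=1$. Then $|c_2|=\kappa:=\kappa(\phi)$. Let $k_0$ be the largest nonpositive integer with $4^{k_0}\kappa\le1$, so that $|k_0|\lesssim L:=L(\phi)$. We apply Theorem \ref{thm:single} in three ranges.

\emph{The range $k\le k_0$.} Here $\|a_k\|_{C^1}\lesssim4^{k-k_0}$, so $\|B_k\|_\alpha\lesssim4^{k-k_0}$.

\emph{The range $k_0<k\le0$.} We may take $\lambda\sim3+\kappa$, so $\|B_k\|_\alpha\lesssim L^3$.

\emph{The range $k>0$.} The polynomial $\Psi(s)=\partial_s^3[\phi(2^ks)]$ has a coefficient of size at least $2^{3k}$, and
\[
\partial_s^2\big[\phi(2^k(s+h))-\phi(2^ks)\big]=h\int_0^1\Psi(s+uh)\dd u .
\]
On polynomials of degree at most $d-3$, the map $\Psi\mapsto\int_0^1\Psi(\cdot+uh)\dd u$ is unipotent. Its inverse is therefore bounded uniformly for $|h|\le2$. So the phase of the integral defining $\widehat{\Delta_ha_k}(\xi)$ has a coefficient of size $\gtrsim2^{3k}|h|$ in some degree $\ge2$. Van der Corput's lemma for polynomials \cite[Proposition 2.1]{SW} bounds this integral by $C(2^{3k}|h|)^{-1/d}$. Hence $\gamma(a_k)\lesssim2^{-3k/d}$. With $\lambda\sim(3+\kappa)2^{dk}$ we get $\|B_k\|_\alpha\lesssim(k+L)^32^{-3\delta k/d}$.

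For $p<1$, these bounds and Theorem \ref{thm:low} give $\|B^\phi\|_\alpha\lesssim L^{3+1/p}\le L^6$. For $p\ge1$, we also have $\|B_k\|_\alpha\lesssim1$ for every $k$, and so
\[
\|B^\phi\|_\alpha\lesssim1+|k_0|+\sum_{k>0}\min\big(1,(k+L)^32^{-3\delta k/d}\big)\lesssim L .
\]

\subsection{Oscillation in both variables}

\begin{corollary}\label{cor:two}
Let each of $\psi,\phi$ be either a power $s^b$ with $0<b\ne2$, or a real polynomial of degree other than $2$. Then the operator obtained from $B^\phi$ by inserting the factor $e(\psi(t))$ is bounded for every $\alpha\in\cR$.
\end{corollary}

\begin{proof}
An affine phase is removed by modulation, which leaves a case already treated. Otherwise normalize the two phases by removing their affine parts, and decompose both kernels by \eqref{eq:kernel}. Constants may now depend on the phases.

The terms that contain the truncated kernel in $t$ are obtained from $B^{\mathrm{low}}$ or $B_k$ by averaging modulations of $f_1$. By Lemma \ref{lem:mink} they obey the same bounds as these operators. The terms that contain the truncated kernel in $s$ are symmetric.

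There remain the terms with dyadic indices $j$ in $t$ and $k$ in $s$. They are dominated by $C\,\Pi_{2^j,2^k}$, so their norms at $\alpha'$ are $O(1)$. At $\alpha''$, the argument used for \eqref{eq:middle}, applied in either variable, gives the bound $C\min(2^{-c|j|},2^{-c|k|})$ for some $c>0$. Interpolation gives exponential decay in $|j|+|k|$ at $\alpha$.
\end{proof}

\section{The quadratic phase and the optimality of the range}\label{sec:lower}

\subsection{Gaussian chirps}
Let $0<\varepsilon\le1$ and $\phi(s)=s^2+R(s)$, where $R(s)=\sum_{j=3}^dc_js^j$ with $|c_j|\le\varepsilon^{j/2}$. We allow $R=0$. Put
\[
z=\varepsilon+i,\qquad f(x)=e^{-\pi zx^2}.
\]
We have
\[
(x-t)^2+(x+t+s)^2+(x-s)^2=3x^2+2(t^2+ts+s^2)
\]
and $e^{-2\pi zs^2}e(s^2)=e^{-2\pi\varepsilon s^2}$. Therefore $B^\phi(f,f,f)=\omega f^3$, where
\[
\omega=\int_\R e^{-2\pi\varepsilon s^2}e(R(s))\,\frac{J(s)}{s}\dd s,\qquad J(s)=\pv\int_\R e^{-2\pi z(t^2+ts)}\frac{\mathrm{d}t}{t}.
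\]
Now $J(0)=0$, and differentiating under the integral gives $J'(s)=-\pi\sqrt{2z}\,e^{\pi zs^2/2}$. Thus
\[
J(s)=-\pi\sqrt{2z}\,W(s),\qquad W(s)=\int_0^se^{\pi zv^2/2}\dd v .
\]
Van der Corput's lemma, with phase $\pi v^2/2$ and a monotone amplitude, gives $|W(s)|\lesssim e^{\pi\varepsilon s^2/2}$. Replacing $e(R(s))$ by $1$ therefore changes $\omega$ by at most a constant times
\[
\int_\R e^{-\varepsilon s^2}\frac{|R(s)|}{|s|}\dd s\lesssim\sum_{j=3}^d|c_j|\,\varepsilon^{-j/2}\lesssim1 .
\]
For the main term, the substitution $v=us$ gives
\[
\int_\R e^{-2\pi\varepsilon s^2}\frac{W(s)}{s}\dd s=\int_0^1\zeta(u)^{-1/2}\dd u,\qquad\zeta(u)=2\varepsilon-\frac{zu^2}{2}.
\]
Here $\operatorname{Re}\zeta>0$, the square root is the principal one, and $|\zeta(u)|\le2\varepsilon+u^2/2$. Hence
\[
\operatorname{Re}\zeta(u)^{-1/2}\ge(2|\zeta(u)|)^{-1/2}\ge(4\varepsilon+u^2)^{-1/2}.
\]
The integral of the right-hand side over $[0,1]$ is at least $\frac12\log(1/\varepsilon)$. Since $|\sqrt{2z}|\ge\sqrt2$, we conclude that
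\begin{equation}\label{eq:omega}
|\omega|\ge\frac{\pi}{\sqrt2}\log\frac1\varepsilon-C,
\end{equation}
where $C$ depends only on $d$. On the other hand, $|f(x)|=e^{-\pi\varepsilon x^2}$, so
\[
\|f^3\|_{p,\infty}\sim\varepsilon^{-1/(2p)}\sim\prod_{j=1}^3\|f\|_{p_j}.
\]
Taking $R=0$ and letting $\varepsilon\to0$ proves Theorem \ref{thm:main}(ii). By the invariances listed in Section \ref{sec:red}, it also proves the case $d=2$ of Theorem \ref{thm:poly}.

If $d\ge3$ and $\kappa(\phi)\ge1$, the same invariances reduce $\phi$ to the form above with $\varepsilon=1/\kappa(\phi)$. Then \eqref{eq:omega} gives
\begin{equation}\label{eq:lower}
\|B^\phi\|_\alpha\gtrsim\log\kappa(\phi)-C .
\end{equation}

\subsection{Recovering the bilinear Hilbert transform}
Let $\phi$ be a power or a polynomial, with $\phi(0)=0$. Fix Schwartz functions $f_j$ and a point $x$. The function
\[
g(s)=f_3(x-s)\,H_1\big(f_1,f_2(\cdot+s)\big)(x)
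\]
is Schwartz, so $\int g(s)\big(e(\phi(\varepsilon s))-1\big)\frac{\mathrm{d}s}{s}\to0$ as $\varepsilon\to0$. By dilation invariance and Fatou's lemma,
\[
\|B^0\|_\alpha\le\|B^\phi\|_\alpha .
\]
Since $B^0\ne0$, this and \eqref{eq:lower} give the lower bound in Theorem \ref{thm:poly}, whose proof is now complete.

Next, as $\tau\to+\infty$,
\[
|B^0(f_1,f_2,M_\tau f_3)(x)|=\Big|\pv\int g(s)e(-\tau s)\frac{\mathrm{d}s}{s}\Big|\longrightarrow\pi|g(0)|=\pi\,|H_1(f_1,f_2)(x)f_3(x)| .
\]
By Fatou's lemma again,
\[
\pi\|H_1(f_1,f_2)f_3\|_p\le\|B^0\|_\alpha\prod_{j=1}^3\|f_j\|_{p_j}.
\]
Taking the supremum over $\|f_3\|_{p_3}\le1$, we find that $H_1$ maps $L^{p_1}\times L^{p_2}$ into $L^q$ with $\frac1q=\alpha_1+\alpha_2$. The operator $B^0$ is symmetric in $f_1$ and $f_3$, and $H_1$ is antisymmetric, so the same holds for $(p_2,p_3)$. This proves Theorem \ref{thm:main}(iii).

\end{document}
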